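\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\numberwithin{prop}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\Lg}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}

\title[Fractional moments of cubic $L$-functions]{Fractional moments of cubic Dirichlet $L$-functions at the central point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $2k$-th moment of $|L(1/2,\chi)|$, over primitive cubic Dirichlet characters of conductor at most $Q$ and coprime to $3$, has the conjectured order $Q(\log Q)^{k^2}$ for every real $0\le k\le 1$. The conjectured lower bound thereby becomes unconditional for all $k\geq 0$. We also obtain a Gaussian bound for the frequency of large central values. The proofs use a large sieve inequality for cubic characters with no $\varepsilon$-loss.
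\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

In 2000 Keating and Snaith \cite{KS} predicted the size of all real moments of central values in families of $L$-functions. Let $\F(Q)$ be the set of primitive Dirichlet characters of order $3$ whose conductor is at most $Q$ and coprime to $3$, so that $\#\F(Q)\asymp Q$. This family is unitary, and the prediction implies that
\begin{equation}\label{conj}
\sum_{\chi\in\F(Q)}|L(1/2,\chi)|^{2k}\asymp_k Q(\log Q)^{k^2}\qquad(k\ge0).
\end{equation}
Baier and Young \cite{BY} evaluated the mean of $L(1/2,\chi)$ and bounded the second moment by $Q^{6/5+\varepsilon}$. Gao and Zhao \cite{GZ} proved the lower bound in \eqref{conj} for $k\ge1/2$. Under the Generalized Riemann Hypothesis they also proved the lower bound for $k<1/2$ and, by the method of Soundararajan and Harper \cite{S09,Har}, the upper bound. Our main result is unconditional.

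\begin{thm}\label{moments}
For every fixed real $0\le k\le1$ and all large $Q$,
\[
\sum_{\chi\in\F(Q)}|L(1/2,\chi)|^{2k}\asymp_k Q(\log Q)^{k^2}.
\]
\end{thm}

Together with \cite{GZ}, this settles the lower bound in \eqref{conj} for every $k\ge0$. The upper bound for $k>1$ remains conditional.

The $2k$-th moment should come from values of size about $(\log Q)^k$. For the Riemann zeta function the frequency of such values was conjectured by Radziwi\l\l\ \cite{Rad}, and Arguin and Bailey \cite{AB} proved an upper bound of the conjectured order for $k<2$. We prove the corresponding bound in our family.

\begin{thm}\label{tails}
For every fixed $0<k<1$, as $Q\to\infty$,
\[
\frac{Q}{(\log Q)^{k^2+o(1)}}\le\#\big\{\chi\in\F(Q):|L(1/2,\chi)|\ge(\log Q)^k\big\}\ll_k\frac{Q}{(\log Q)^{k^2}\sqrt{\log\log Q}}.
\]
\end{thm}

The methods of Radziwi\l\l--Soundararajan \cite{RS}, Heap--Radziwi\l\l--Soundararajan \cite{HRS} and Heap--Soundararajan \cite{HS} would give Theorem \ref{moments} from a second moment twisted by a Dirichlet polynomial of length $Q^\delta$. Such a moment is known for cubic Hecke characters of $\mathbb Q(\sqrt{-3})$ \cite{DFDS}, but we do not have it for $\F(Q)$. We use the following inequality instead. Write $n^*$ for the product of the primes $p\neq3$ dividing $n$.

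\begin{thm}\label{sieve}
For $Q,N\ge1$ and complex numbers $a_n$ supported on cube-free integers,
\[
\sum_{\chi\in\F(Q)}\Big|\sum_{N\le n^*\le2N}a_n\chi(n)\Big|^2\ll(Q+N^2)\sum_{n}|a_n|^2\prod_{p\mid n}(1+p^{-1/2}).
\]
\end{thm}

The large sieve constant in \cite{BY} is $Q^{1+\varepsilon}$ only for $N\le Q^{2/5}$. Theorem \ref{sieve} reaches the length $\sqrt Q$ of the approximate functional equation. It comes from an exact orthogonality relation with positive weights. Positive semi-definiteness of Dirichlet coefficients is also used for large sieve inequalities by Pascadi and Thorner \cite{PT}. For quadratic characters, the $\varepsilon$-loss in Heath-Brown's inequality \cite{HB} was recently removed on dyadic intervals \cite{Dy}.

Theorem \ref{sieve} leaves no room for a mollifier. Li \cite{Li} met a similar borderline for quadratic twists of modular forms, and as he does we treat the longest terms separately. We then cut the remaining terms into ranges $\log(\sqrt Q/n)\asymp y$ and mollify each range only at primes below $e^y$. Such a range contributes about $y^{k^2}$, and these contributions sum geometrically when $k>0$. For the lower bound we add a cutoff which allows us to discard the part of the mollifier that is too long for a given range. The estimates are not uniform as $k\to0$, and they do not give non-vanishing for a positive proportion of $\F(Q)$.

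\section{Proof of Theorems \ref{moments} and \ref{tails}}

We assume Theorem \ref{sieve}, which is proved in Section 3. Fix $0<k\le1$. Implied constants may depend on $k$, and $C$ denotes a constant which may change at each occurrence. Put
\[
\Lg=\log Q,\qquad y_0=\Lg^{k^2/2}.
\]
Unless indicated otherwise, $\chi$ runs over $\F(Q)\setminus\F(Q/2)$ and $q$ is its conductor. It suffices to prove the bounds for this dyadic family.

Cubic characters are even. Hence $L(1/2,\chi)=S+\epsilon_\chi\overline S$ with $|\epsilon_\chi|=1$, where
\[
S=\sum_n\frac{\chi(n)}{\sqrt n}V\Big(\frac n{\sqrt q}\Big),\qquad V(x)=\frac1{\Gamma(1/4)}\int_{\pi x^2}^\infty e^{-t}t^{-3/4}\,dt .
\]
Fix a smooth $\vartheta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The function $U(t)=\vartheta(t)-\vartheta(t/2)$ is supported in $[1,4]$. Set
\[
B_y=\sum_n\frac{\chi(n)}{\sqrt n}U\Big(\frac{\log(\sqrt Q/n)}y\Big),\qquad
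\mathcal R=\sum_n\frac{\chi(n)}{\sqrt n}\bigg(V\Big(\frac n{\sqrt q}\Big)-\vartheta\Big(\frac{\log(\sqrt Q/n)}{y_0}\Big)\bigg).
\]
With $y$ running over the numbers $2^iy_0\le\Lg$, $i\geq0$, we have
\begin{equation}\label{decomp}
|L(1/2,\chi)|\le2|\mathcal R|+2\sum_y|B_y|.
\end{equation}
We begin with two direct consequences of the large sieve.

\begin{prop}\label{p1}
We have $\sum_\chi|\mathcal R|^2\ll Q\Lg^{k^2}$. Moreover, if $R\le Q^{10}$ and $s=1/2+1/\Lg+it$, then the sum of $|L(s,\psi)|^2$ over all primitive cubic characters $\psi$ of conductor at most $R$ is $\ll R\Lg^2(2+|t|)^2$.
\end{prop}

\begin{proof}
If $|c_n|\le1$, then for all $Q,N\geq1$,
\begin{equation}\label{dyadic}
\sum_{\chi\in\F(Q)}\Big|\sum_{N\le n<2N}\frac{c_n\chi(n)}{\sqrt n}\Big|^2\ll Q+N^2.
\end{equation}
Indeed, write $n=n_0d^3$ with $n_0$ cube-free. By Theorem \ref{sieve}, the terms with a given $d$ and with $n_0/n_0^*\asymp2^i$ contribute $\ll(Q+N^2)d^{-3}2^{-i}$. Minkowski's inequality in $d$ and $i$ gives \eqref{dyadic}.

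On $Q/2<q\le Q$ we may let $c_n$ depend on $q$, provided that $|c_n|+|q\,\partial_qc_n|\le1$. This follows from $|f(q)|\le|f(Q)|+\int_{Q/2}^Q|f'|$ and Minkowski's inequality.

The weight in $\mathcal R$ and its image under $q\,\partial_q$ are $O(e^{-n/\sqrt Q})$, and they are $O((n/\sqrt Q)^{1/2})$ when $n\le\sqrt Qe^{-2y_0}$. Summing over dyadic ranges of $n$ gives $\sum_\chi|\mathcal R|^2\ll Qy_0^2$.

For the second assertion, split the conductor dyadically and use the approximate functional equation \cite[Theorem 5.3 and Proposition 5.4]{IK}. Its weights satisfy the same conditions with the bound $(1+n/\sqrt{R(2+|t|)})^{-3}$, so \eqref{dyadic} applies again. A component of $\psi$ modulo $9$ is absorbed into the coefficients.
\end{proof}

Next we compare twisted second moments of $B_y$ with a random model. Let $\OO=\mathbb Z[e^{2\pi i/3}]$, and let $(\frac\cdot\cdot)$ be its cubic residue symbol. For primes $p\ne3$ put $X(p)=(\frac{x_p}p)$, where the $x_p$ are independent and uniform in $\OO/p\OO$. Thus $X(p)=0$ with probability at most $2/p$, and otherwise $X(p)$ is uniform among the cube roots of unity. Extend $X$ completely multiplicatively, and put
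\[
\zeta_y(\xi)=\prod_{p\le e^y,\ p\ne3}\big(1-X(p)p^{-1/2+(1+i\xi)/y}\big)^{-1}.
\]
A \emph{polynomial of size $Z$} is an expression
\[
M(\chi)=\sum_{ab\le Z}c(a,b)\chi(a)\overline{\chi(b)},\qquad\sum_{a,b}|c(a,b)|\le Z.
\]
We call it \emph{non-negative} if $M(f)\ge0$ for every completely multiplicative $f$ whose values are zero or cube roots of unity.

\begin{prop}\label{p2}
There is an absolute $\delta>0$ with the following property. Let $y_0\le y\le\Lg$, and let $M$ be a non-negative polynomial of size $e^{\delta y}$ involving only primes in $(3,e^y]$. Then $\sum_\chi M(\chi)\ll Q\,\E M(X)$, and for any fixed $A>0$,
\[
\sum_\chi|B_y|^2M(\chi)\ll_A Q+Q\int_{\mathbb R}\E\big(|\zeta_y(\xi)|^2M(X)\big)\frac{d\xi}{(1+|\xi|)^A}.
\]
\end{prop}

\begin{proof}
After extracting the power of $3$ from $n$ and applying Minkowski's inequality, we may replace $B_y$ by
\[
B(\chi)=\sum_{3\nmid n}\frac{\chi(n)}{\sqrt n}U\Big(\frac{\log(x/n)}y\Big),
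\]
provided that our bound is uniform in $0<x\le\sqrt Q$. We use Poisson summation in the manner of \cite{S00,Li}.

By cubic reciprocity, each $\chi$ agrees on integers coprime to $3$ with $n\mapsto(\frac un)$ for some $u\in\OO$ with $|u|^2=q$; see \cite[Section 2]{BY}. By positivity we extend the sum to all $u\in\OO$, with weight $\Phi(u/\sqrt Q)$. Here $\Phi\geq0$ is a Schwartz function on $\mathbb C$ which is at least $1$ on the unit disc and has compactly supported Fourier transform. The lattice $\OO$ is self-dual for $\langle r,u\rangle=\operatorname{Tr}(ru/\sqrt{-3})$. So, for $3\nmid mn$,
\begin{equation}\label{poisson}
\sum_{u\in\OO}\Phi\Big(\frac u{\sqrt Q}\Big)\Big(\frac um\Big)\overline{\Big(\frac un\Big)}=\frac Q{mn}\sum_{r\in\OO}\gamma_r(m,n)\widehat\Phi\Big(\frac{r\sqrt Q}{mn}\Big),
\end{equation}
where
\[
\gamma_r(m,n)=\frac1{mn}\sum_{u\in\OO/mn\OO}\Big(\frac um\Big)\overline{\Big(\frac un\Big)}e^{2\pi i\langle r,u\rangle/(mn)}.
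\]
The term $r=0$ is $Q\widehat\Phi(0)\E X(m)\overline{X(n)}$. It is the only term when $mn\le Q^{1/3}$, which proves the first assertion.

\smallskip
\emph{The Gauss sums.} We have $(\frac cp)=1$ for rational integers $c$ coprime to $p$. Hence $\gamma_r$ is multiplicative in the pair $(m,n)$. For $r\ne0$ write $r=dr_0$, where $d\in\mathbb N$ and $r_0$ has no rational prime divisor. Let $p^j\,\|\,d$.

For $\alpha+\beta\ge1$, the symbol $f(u)$ occurring in $\gamma_r(p^\alpha,p^\beta)$ has period $p$. It is constant on each of the $p+1$ punctured $\mathbb F_p$-lines of $\OO/p\OO$. If $p\nmid r'$, then $\langle r',\cdot\rangle$ vanishes only on the line through $\overline{r'}$, so
\[
\sum_{u\in\OO/p\OO}f(u)e^{2\pi i\langle r',u\rangle/p}=pf(\overline{r'})-\sum_{\text{lines}}f .
\]
The last sum is zero if $f$ is non-principal, and in all cases the right side has modulus at most $p$. Therefore
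\begin{equation}\label{gauss}
|\gamma_r(p^\alpha,p^\beta)|\le p^{\min(\alpha+\beta,j)},\qquad\gamma_r(p^\alpha,p^\beta)=0\quad\text{if }\alpha+\beta>j+1,
\end{equation}
and $\gamma_r(1,p)=\overline{\gamma_r(p,1)}=(\frac{r_0}p)$ when $j=0$.

By reciprocity and its supplements, $n\mapsto(\frac{r_0}n)$ is a Dirichlet character modulo $9|r_0|^2$ of order dividing $3$. Let $\psi$ be the primitive character inducing it. The two can differ at $p\neq3$ only if $p^3$ divides $|r_0|^2$. Let $\nu(r_0)$ be the number of primes whose cube divides $|r_0|^2$. For $a,b$ occurring in $M$, consider
\[
Z_r(s,s')=\sum_{3\nmid mn}\gamma_r(am,bn)m^{-s}n^{-s'}.
\]
Its Euler factor at $p\nmid3abd$ is $1+\overline{(\frac{r_0}p)}p^{-s}+(\frac{r_0}p)p^{-s'}$. On $\Re s=\Re s'=\sigma\geq1/2$, by \eqref{gauss}, each other factor has modulus at most $(j+2)^2p^{v_p(ab)+j\max(0,1-\sigma)}$. Thus, with $\tau$ the divisor function,
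\begin{equation}\label{Z1}
Z_r(s,s')\ll(ab\,\tau(d)\Lg)^C\qquad(\sigma=1+1/\Lg).
\end{equation}
If $\psi\neq1$, then $Z_r$ is holomorphic in $\Re s,\Re s'>1/2$, and
\begin{equation}\label{Z2}
Z_r(s,s')\ll(ab\,\tau(d)\Lg)^Cd^{1/2}4^{\nu(r_0)}|L(s,\overline\psi)L(s',\psi)|\qquad(\sigma=1/2+1/\Lg).
\end{equation}

\smallskip
\emph{The non-zero frequencies.} Split smoothly into $O(\Lg^2)$ boxes $m\asymp N_1$, $n\asymp N_2$, where $N_1,N_2\ll\sqrt Qe^{-y}$. In \eqref{poisson}, applied to $(am,bn)$, only frequencies with $|r|^2\le R$ occur, where $R\asymp(abN_1N_2)^2/Q$. The weights have bounded derivatives in $\log m$ and $\log n$. By Mellin inversion, a given $r$ therefore contributes
\[
\ll Q(N_1N_2)^{\sigma-3/2}\iint\frac{|Z_r(\sigma+it,\sigma+it')|}{(1+|t|)^{10}(1+|t'|)^{10}}\,dt\,dt' .
\]

If $\psi=1$, then $r_0$ is a cube up to a unit and a factor $\sqrt{-3}$. For each $d\le\sqrt R$ there are $O((R/d^2)^{1/3})$ such $r_0$. By \eqref{Z1}, these frequencies contribute
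\[
\ll(ab\Lg)^CQ(N_1N_2)^{-1/2}\sqrt R\ll(ab\Lg)^CQe^{-y}.
\]

Now fix $\psi\ne1$. It determines modulo $3$ the exponent in $r_0$ of each split prime dividing $r_0$. So an Euler product shows that the sum of $4^{\nu(r_0)}|r_0|^{-2}$, over the $r_0$ giving $\psi$, is $\ll\Lg^C/\operatorname{cond}\psi$. Use $1\le R/(d^2|r_0|^2)$, then \eqref{Z2} and Proposition \ref{p1}. The frequencies with $\psi\neq1$ contribute
\[
\ll(ab\Lg)^CQ(N_1N_2)^{-1}R\ll(ab\Lg)^CQe^{-2y}.
\]
All these exponents $C$ are absolute. For $\delta$ small enough, summing over $a,b$ and the boxes gives
\[
\sum_\chi|B(\chi)|^2M(\chi)\ll Q+Q\,\E\big(|B(X)|^2M(X)\big).
\]

\smallskip
\emph{The zero frequency.} Write $U(t)=\int\widetilde U(\xi)e^{-(1+i\xi)t}d\xi$ with $\widetilde U$ Schwartz. Let $\sum'$ run over integers with no prime factor up to $e^y$. Then
\[
B(X)=\sideset{}{'}\sum_{n\le x}\frac{X(n)}{\sqrt n}\int\widetilde U(\xi)\Big(\frac nx\Big)^{(1+i\xi)/y}\zeta_y(\xi)\,d\xi .
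\]
The $X(n)$ with $n$ cube-free are orthogonal. Hence, by Cauchy--Schwarz, $\E|\sum c_nX(n)|^2\ll\sum_dd^{3/2}\sum_n|c_{nd^3}|^2$. The upper bound sieve gives $\sum'_{t<n\le te^y}1/n\ll1$ for all $t>0$, so
\[
\sum_dd^{-3/2}\sideset{}{'}\sum_{n\le x/d^3}\frac1n\Big(\frac{nd^3}x\Big)^{2/y}\ll1 .
\]
Conditionally on $X(p)$ for $p\le e^y$, the mean of $|B(X)|^2$ is therefore $\ll\int|\widetilde U(\xi)||\zeta_y(\xi)|^2d\xi$. This completes the proof.
\end{proof}

We now construct the mollifiers from truncated exponentials, following \cite{RS,HRS}. Let $p_0\geq3$ be a large absolute constant. Let $A\geq2+2/k$ be large in terms of $k$, and let $j_0$ be large in terms of $k$ and $A$. Put $z_j=\exp(\Lg e^{-j^2})$, and let $J$ be the largest integer with $z_{J+1}>p_0$. Define $I_j=(z_{j+1},z_j]$ for $j_0\le j<J$, and $I_J=(p_0,z_J]$. Set
\[
P_j=\sum_{p\in I_j}\frac{\chi(p)}{\sqrt p},\qquad\sigma_j=\sum_{p\in I_j}\frac1p,\qquad\ell_j=10j^2 .
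\]
By Mertens' theorem, $j\le\sigma_j\le5j$ and $\sum_j\sigma_j=\log\Lg+O(1)$.

Let $E_\ell(x)=\sum_{r\le\ell}x^r/r!$. It is positive on $\mathbb R$ when $\ell$ is even, and termwise estimation gives, for complex $x$,
\begin{equation}\label{taylor}
|E_\ell(x)-e^x|\le e^{-\ell+3|x|},\qquad|E_\ell(x)|\le(12\rho/\ell)^\ell\quad\text{if }\rho\ge\max(|x|,\ell/10).
\end{equation}
For real $|\alpha|\le A$ define the non-negative polynomials
\[
T_j=\big(20A|P_j|/\ell_j\big)^{\lceil2/k\rceil\ell_j},\qquad W_j(\alpha)=E_{\ell_j}(\alpha\Re P_j)+T_j .
\]
Since $(x/n)^n\le e^{x-n}$ for $x\geq0$, we have $T_j\le e^{-\ell_j+C|P_j|}$. Call $j$ \emph{good} for $\chi$ if $A|P_j|\le\ell_j/10$. If $j$ is not good, then $T_j\ge1$. If $j$ is good, then
\begin{equation}\label{good}
|e^{-x}E_{\ell_j}(x)-1|\le e^{-\ell_j/2}\qquad(|x|\le A|P_j|).
\end{equation}

For $y_0\le y\le\Lg$ let $j(y)$ be the least $j\ge j_0$ with $\Lg e^{-j^2+j}\le y$. Then
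\begin{equation}\label{jy}
j(y)\ll1+\sqrt{\log(\Lg/y)},\qquad\log z_{j(y)}\le y\ll e^{3j(y)}\log z_{j(y)},
\end{equation}
and in particular $j(y)\le J$. Every polynomial that we attach to $I_j$ has size $z_j^{O(j^2)}$, with a constant independent of $j_0$. For $j_0$ large, a product of them over $j\ge j(y)$ thus has size $e^{\delta y}$, as Proposition \ref{p2} requires. The size of a product over all $j$ can be made an arbitrarily small power of $Q$.

Expectations are computed prime by prime. Let $\beta\in\{0,1,2\}$, and let $\alpha\in\mathbb C$ and $\theta\in\mathbb R$ be bounded. Let $w=0$, or let $\Re w=1/y$ and $p\le e^y$. Since $\E X(p)=\E X(p)^2=0$, Taylor expansion gives
\begin{equation}\label{local}
\bigg|\E\frac{\exp\big((\Re(\alpha X(p))+i\theta\Re X(p))/\sqrt p\big)}{|1-X(p)p^{w-1/2}|^\beta}\bigg|\le\exp\bigg(\frac{|\beta p^w+\alpha|^2-\theta^2}{4p}+O(p^{-3/2})\bigg),
\end{equation}
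with equality when $\theta=0$. Take $\alpha\in\{\pm2C,\pm2iC\}$ and multiply over $p\in I_j$. This yields
\begin{equation}\label{error}
\E\Big(e^{-\ell_j+C|P_j|}\prod_{p\in I_j}|1-X(p)p^{w-1/2}|^{-\beta}\Big)\ll e^{-\ell_j+O(j)}\ll e^{-\ell_j/2}.
\end{equation}
For $w=(1+i\xi)/y$ we shall also use
\begin{equation}\label{shift}
\sum_{p\le e^y}\frac{|p^w-1|}p\ll\sum_{p\le e^y}\frac1p\min\Big(1,\frac{(1+|\xi|)\log p}{y}\Big)\ll\log(2+|\xi|).
\end{equation}

\begin{prop}\label{p3}
Let $y_0\le y\le\Lg$ and $\Lambda_y=\Lg^{k^2}(y/\Lg)^{k^2/2}$. Then
\[
\sum_\chi\prod_{j\ge j(y)}W_j(2k)\ll Q\Lambda_y,\qquad\sum_\chi|B_y|^2\prod_{j\ge j(y)}W_j(2k-2)\ll Q\Lambda_y .
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{p2}. The expectations factor over the intervals $I_j$ and the remaining primes. By \eqref{taylor}, \eqref{local} and \eqref{error}, replacing $W_j(\alpha)$ by $e^{\alpha\Re P_j}$ multiplies the $j$-th factor by $1+O(e^{-\ell_j/2})$.

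Write $z=z_{j(y)}$. By \eqref{local}, the first expectation is $\ll(\log z)^{k^2}\le y^{k^2}$. The second is
\[
\ll\exp\bigg(\sum_{p\le z}\frac{|p^w+k-1|^2}p+\sum_{z<p\le e^y}\frac{|p^w|^2}p\bigg)\ll(\log z)^{k^2}\frac y{\log z}(2+|\xi|)^C,
\]
by \eqref{shift}. Finally, \eqref{jy} gives $(\log z)^{k^2}y/\log z\ll y^{k^2}e^{3j(y)}\ll\Lambda_y$.
\end{proof}

\subsection*{Proof of Theorem \ref{moments}}
The case $k=0$ is the count of $\F(Q)$, so let $0<k\le1$.

\smallskip
\emph{The upper bound.} Whether or not $j$ is good,
\[
W_j(2k-2)^kW_j(2k)^{1-k}\ge1-e^{-\ell_j/2}.
\]
H\"older's inequality and Proposition \ref{p3} therefore give $\sum_\chi|B_y|^{2k}\ll Q\Lambda_y$. Proposition \ref{p1} gives $\sum_\chi|\mathcal R|^{2k}\ll Q\Lg^{k^3}$. The quantity $\|\cdot\|_{2k}^{\min(1,2k)}$ is subadditive, and the $\Lambda_y$ form a geometric progression bounded by $\Lg^{k^2}$. The upper bound now follows from \eqref{decomp}.

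\smallskip
\emph{The twisted first moment.} Let $Y$ be completely multiplicative with independent $Y(p)$. We take $Y(p)=0$ with probability $2/(p+2)$ if $p\equiv1\pmod3$, and with probability $0$ for other $p$. When non-zero, $Y(p)$ is uniform among the cube roots of unity. The estimates \eqref{local} and \eqref{error} hold for $Y$ too.

Fix a non-zero smooth $\Phi_1\ge0$ supported in $(1/2,1)$. There are constants $c,\eta,A_1>0$ such that, uniformly for integers $l\ge1$,
\begin{equation}\label{first}
\sum_\chi L(1/2,\chi)\chi(l)\Phi_1(q/Q)=cQ\sum_{nl\text{ a cube}}\frac{\E Y(nl)}{\sqrt n}+O(Q^{1-\eta}l^{A_1}).
\end{equation}
This is a weak form of the unconditional twisted first moment of Gao and Zhao \cite{GZ}, which extends the case $l=1$ in \cite[Theorem 1.1]{BY}.

\smallskip
\emph{The test polynomial.} Put $\epsilon_j=e^{-10j/k}$. Let $h_j$ be the convolution of the indicator of $[k\sigma_j/4,7k\sigma_j/4]$ with the probability density proportional to $\big(\frac{\sin(x/j)}{x/j}\big)^{2mj}$. If the integer $m$ is large in terms of $k$, this density has mass at most $\epsilon_j$ on $|x|\ge kj/4$. Hence $0\le h_j\le1$, and
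\[
h_j(x)\le\epsilon_j\quad(x\le0),\qquad h_j(x)\ge1-\epsilon_j\quad(|x-k\sigma_j|\le k\sigma_j/2).
\]
Also $h_j(x)=\int_{-2m}^{2m}\widehat h_j(\xi)e^{i\xi x}d\xi$ with $\int|\widehat h_j|\ll j$. We take $A\ge2m+1$ and define
\[
\phi_j=\int\widehat h_j(\xi)E_{\ell_j}\big((k-1)P_j+k\overline{P_j}+i\xi\Re P_j\big)\,d\xi,\qquad\Psi=\prod_{j=j_0}^J\phi_j .
\]
By \eqref{taylor},
\begin{equation}\label{phi}
\phi_j=e^{(k-1)P_j+k\overline{P_j}}h_j(\Re P_j)+O(je^{-\ell_j+C|P_j|}).
\end{equation}

Since $\overline{\chi(b)}=\chi(b^2)$, we may apply \eqref{first} to each term of $\Psi$. The total error is $O(Q^{1-\eta/2})$ if $j_0$ is large. The main term factors, and each prime outside the $I_j$ contributes a factor at least $1$. So the main term has modulus at least
\[
cQ\prod_j|\E\,\mathcal Z_j\phi_j(Y)|,\qquad\mathcal Z_j=\prod_{p\in I_j}(1-Y(p)p^{-1/2})^{-1}.
\]
We have
\[
\E\,\mathcal Z_je^{(k-1)P_j+k\overline{P_j}}=\prod_{p\in I_j}\Big(1+\frac{k^2}p+O(p^{-3/2})\Big).
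\]
Moreover $1-h_j(x)\le\epsilon_j+2e^{-k^2\sigma_j/2}\cosh(k(x-k\sigma_j))$. By \eqref{local} with $\beta=1$, inserting $h_j(\Re P_j)$ changes the last expectation by $O(e^{k^2\sigma_j}(\epsilon_j+e^{-k^2\sigma_j/4}))$. The error in \eqref{phi} is handled by \eqref{error}. The relative errors are summable in $j$, and are small for $j\ge j_0$. Therefore
\begin{equation}\label{lower}
\sum_\chi|L(1/2,\chi)\Psi|\gg Q\Lg^{k^2}.
\end{equation}

\smallskip
\emph{The lower bound.} Put
\[
G_j=\min\big(1,W_j(2k-2)\big),\qquad H_j=W_j(2k)+(2\epsilon_j)^{2/k}W_j(-2/k).
\]
We claim that
\begin{equation}\label{pointwise}
|\phi_j|^2\le(1+O(e^{-j}))G_j^{1-k}H_j^k .
\end{equation}
If $j$ is not good, then $G_j=1$. In this case \eqref{taylor} gives $|\phi_j|\le(20A|P_j|/\ell_j)^{\ell_j}$, so $|\phi_j|^2\le T_j^k\le H_j^k$.

If $j$ is good, put $x=\Re P_j$. By \eqref{good}, $|\phi_j|\le e^{(2k-1)x}(h_j(x)+\epsilon_j)$. The following lower bounds for $G_j$ and $H_j$ hold up to factors $1-e^{-\ell_j/2}$. For $x\ge0$ we have $G_j\ge e^{(2k-2)x}$ and $H_j\ge e^{2kx}$, and $(2k-2)(1-k)+2k^2=4k-2$. For $x<0$ we have $G_j\ge1$ and $H_j^k\ge(2\epsilon_j)^2e^{-2x}$, while $|\phi_j|\le2\epsilon_je^{-x}$. This proves \eqref{pointwise}.

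Let $G=\prod G_j$ and $H=\prod H_j$. The second term of $H_j$ has expectation $\ll\epsilon_j^{2/k}e^{\sigma_j/k^2}\ll e^{-j}$. So the proof of Proposition \ref{p3} gives $\sum_\chi H\ll Q\Lg^{k^2}$.

Since every $G_j\le1$, we have $G\le1$ and $G\le\prod_{j\ge j(y)}W_j(2k-2)$ for every $y$. This is the purpose of the cutoff $h_j$. By \eqref{decomp}, Minkowski's inequality and Propositions \ref{p1} and \ref{p3},
\[
\sum_\chi|L(1/2,\chi)|^2G\ll Q\Big(\Lg^{k^2/2}+\sum_y\Lambda_y^{1/2}\Big)^2\ll Q\Lg^{k^2}.
\]
We finish with H\"older's inequality, as in \cite{HS}. By \eqref{lower} and \eqref{pointwise},
\[
Q\Lg^{k^2}\ll\Big(\sum_\chi|L(1/2,\chi)|^{2k}\Big)^{\frac12}\Big(\sum_\chi|L(1/2,\chi)|^2G\Big)^{\frac{1-k}2}\Big(\sum_\chi H\Big)^{\frac k2},
\]
and the lower bound follows. \qed

\subsection*{Proof of Theorem \ref{tails}}
Let $0<k<1$. We first show that, for all $\lambda>0$,
\begin{equation}\label{weak}
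\#\{\chi:|B_y|>\lambda\}\ll Q\Lambda_y\lambda^{-2k}(\log\Lg)^{-1/2}.
\end{equation}
Attach to $\chi$ the least $j\in[j(y),J+1]$ such that every $i$ with $j\le i\le J$ is good. Put $S_j=\sum_{i\ge j}\Re P_i$ and $s_j=\sum_{i\ge j}\sigma_i$. If $j=j(y)$, set $T=\tau_j=1$. Otherwise set $T=T_{j-1}$ and $\tau_j=e^{-j}$. In either case $T\ge1$ for the characters with index $j$.

For $v\in\mathbb Z$ and $\alpha\in\{k,k-1\}$ let
\[
F_\alpha=\int_{-1/2}^{1/2}e^{-iuv}\prod_{r\ge j}E_{\ell_r}\big((\alpha+iu)\Re P_r\big)\,du .
\]
If $\chi$ has index $j$ and $v\le S_j<v+1$, then $|F_\alpha|\gg e^{\alpha v}$ by \eqref{good}. We claim that
\begin{equation}\label{localised}
\sum_\chi T|F_k|^2+\sum_\chi|B_y|^2T|F_{k-1}|^2\ll\frac{Q\Lambda_y\tau_j}{\sqrt{1+s_j}} .
\end{equation}
Apply Proposition \ref{p2}, expand $|F_\alpha|^2$ as an integral over $u,u'$, and argue as in Proposition \ref{p3}, with $\theta=u-u'$ in \eqref{local}. As $|\theta|\le1$, the errors \eqref{error} are still summable relative to the bounds \eqref{local}. The intervals $I_r$ with $r\ge j$ give the extra factor $e^{-\theta^2s_j/4}$, whose integral is $\ll(1+s_j)^{-1/2}$. If $j>j(y)$, the interval $I_{j-1}$ contributes $O(e^{-5(j-1)^2})$ by \eqref{error}, and the larger primes contribute $O(e^{j^2}(2+|\xi|)^C)$. This proves \eqref{localised}.

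It follows that the number of $\chi$ with index $j$, $v\le S_j<v+1$ and $|B_y|>\lambda$ is
\[
\ll\min\big(e^{-2kv},\lambda^{-2}e^{(2-2k)v}\big)\frac{Q\Lambda_y\tau_j}{\sqrt{1+s_j}} .
\]
The sum of the minimum over $v$ is $\ll\lambda^{-2k}$. We have $s_j\gg\log\Lg$ if $j=j(y)$ or $j\le\frac12\sqrt{\log\Lg}$. Hence $\sum_j\tau_j(1+s_j)^{-1/2}\ll(\log\Lg)^{-1/2}$, and \eqref{weak} follows.

By \eqref{decomp}, if $|L(1/2,\chi)|\ge\lambda$, then either $|\mathcal R|\ge\lambda/4$ or $|B_y|\gg\lambda(y/\Lg)^{k/8}$ for some $y$. Using \eqref{weak} and $\sum_\chi|\mathcal R|^{2k}\ll Q\Lg^{k^3}$, we obtain
\[
\#\{\chi:|L(1/2,\chi)|\ge\lambda\}\ll Q\Lg^{k^2}\lambda^{-2k}(\log\Lg)^{-1/2}.
\]
Sum over dyadic ranges of the conductor, and then take $\lambda=\Lg^k$. This gives the upper bound.

For the lower bound, fix $\varepsilon>0$ with $k+2\varepsilon<1$ and put $\kappa=k+\varepsilon$. By Theorem \ref{moments} for $k$ and for $k+2\varepsilon$, the characters with $|L(1/2,\chi)|\notin[\Lg^k,\Lg^{k+2\varepsilon}]$ contribute $O(Q\Lg^{\kappa^2-\varepsilon^2})$ to the $2\kappa$-th moment. That moment is $\gg Q\Lg^{\kappa^2}$. So the number of remaining characters is $\gg_\varepsilon Q\Lg^{\kappa^2-2\kappa(k+2\varepsilon)}=Q\Lg^{-k^2-O(\varepsilon)}$. \qed

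\section{Proof of Theorem \ref{sieve}}

Let $\eta>0$ be a small absolute constant, to be chosen at the end. After splitting the sum into boundedly many parts, we may assume that it runs over a set $\mathcal N$ of cube-free integers with $N\le n^*\le e^\eta N$, all in one of the nine classes of $\mathbb Q_3^\times/(\mathbb Q_3^\times)^3$. Write
\[
\rho(n)=\prod_{p\mid n}(1+p^{-1/2}),\qquad\|a\|^2=\sum_{n\in\mathcal N}\rho(n)|a_n|^2.
\]
All matrices below are indexed by the finite set $\mathcal N$. We write $K[a]=\sum_{m,n}a_m\overline{a_n}K(m,n)$, and $K\succeq0$ means that $K$ is positive semi-definite.

\subsection*{A functional equation}
For $m,n\in\mathcal N$ let $F=\mathbb Q[x]/(x^3-m/n)$ and $L_{m,n}(s)=\zeta_F(s)/\zeta(s)$. If $m\ne n$, this is the entire $L$-function of a cubic Hecke character of $\mathbb Q(\sqrt{-3})$. If $m=n$, it is the zeta function of that field.

Since $m/n$ is a cube in $\mathbb Q_3$, the discriminant of $F$ is $-3f^2$, where $f$ is the product of the primes with $v_p(m)\ne v_p(n)$. The functional equations of $\zeta_F$ and $\zeta$ show that $(\kappa f)^s\Gamma(s)L_{m,n}(s)$ is invariant under $s\mapsto1-s$, where $\kappa=\sqrt3/(2\pi)$.

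Put $t=p^{-s}$. The Euler factor of $L_{m,n}$ is $(1-t)^{-1}$ at $p=3$, and it is $1$ at $p\mid f$. At any other prime it is $\Lambda/(1-t^2)$, where $\Lambda=1$ if $p\equiv2\pmod3$, and
\[
\Lambda=\sum_{i\in\mathbb Z}u^it^{|i|},\qquad u=\chi_p(mp^{-v_p(m)})\overline{\chi_p(np^{-v_p(n)})}
\]
if $p\equiv1\pmod3$. Here $\chi_p$ is a fixed cubic character modulo $p$.

Let $b_p=p+2p^{4/3}$. Define $D_{m,n}(s)$ by multiplying $L_{m,n}(s)$, for each $p\mid(m^*,n^*)$, by
\[
1+pt^2\quad\text{if }v_p(m)\ne v_p(n),\qquad1+b_pt^2+p^2t^4\quad\text{if }v_p(m)=v_p(n).
\]
These factors become invariant under $s\mapsto1-s$ when multiplied by $p^s$ and by $p^{2s}$ respectively. Thus
\begin{equation}\label{FE}
\Xi_{m,n}(s):=(\kappa m^*n^*)^s\Gamma(s)D_{m,n}(s)=\Xi_{m,n}(1-s).
\end{equation}
This function is entire if $m\ne n$. If $m=n$, it has simple poles at $0$ and $1$, with residues $O(N^2\rho(n))$.

\subsection*{Positivity of the coefficients}
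Define matrices $K_r$ by
\[
D_{m,n}(s)=\frac{\zeta(2s)}{\zeta(2s+4/3)}\sum_{r\ge1}\frac{K_r(m,n)}{r^s}.
\]
The series converges absolutely for $\Re s>1$. We claim that
\begin{equation}\label{psd}
K_r\succeq0\quad\text{for all }r,\qquad\sum_{\chi\in\F(Q)}\Big|\sum_na_n\chi(n)\Big|^2\le\sum_{r\le Q}K_r[a].
\end{equation}
By the Schur product theorem, we may work one prime at a time. Put $\epsilon=p^{-4/3}$. At $p=3$ the Euler factor of the series is $(1+t)/(1-\epsilon t^2)$, which has non-negative coefficients.

Let $p\ne3$. Let $\mathbf J$ be the all-ones matrix, and let $\mathbf I$ be the indicator of $v_p(m)=v_p(n)$. Let $\mathbf J'$ and $\mathbf I'$ be their entrywise products with the indicator of $p\mid(m,n)$. With products of matrices taken entrywise, the Euler factor $D_p$ of $D$ is
\[
D_p=\mathbf J-\mathbf I+pt^2(\mathbf J'-\mathbf I')+\frac\Lambda{1-t^2}\big(\mathbf I+(b_pt^2+p^2t^4)\mathbf I'\big).
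\]
Therefore
\begin{equation}\label{euler}
\frac{1-t^2}{1-\epsilon t^2}D_p=\mathbf J+\frac{t^2\mathbf A+t^4\mathbf B+(\Lambda-1)\big(\mathbf I+(b_pt^2+p^2t^4)\mathbf I'\big)}{1-\epsilon t^2},
\end{equation}
where
\[
\mathbf A=\epsilon\mathbf J+\mathbf I-\mathbf J+p\mathbf J'+2p^{4/3}\mathbf I',\qquad\mathbf B=(p^2+p)\mathbf I'-p\mathbf J'.
\]
The matrices $u^i$, $\mathbf I$ and $\mathbf I'$ are positive semi-definite. So is $\mathbf B$, because $2\mathbf I'-\mathbf J'\succeq0$.

To treat $\mathbf A$, let $x_v$ be the sum of the $a_n$ with $v_p(n)=v$, and put $x=x_0+x_1+x_2$ and $x'=x_1+x_2$. Then $(\mathbf I-\mathbf J)[a]\ge|x-x'|^2-|x|^2\ge-2|xx'|$. Hence
\[
\mathbf A[a]\ge p^{-4/3}|x|^2-2|xx'|+p^{4/3}|x'|^2\ge0.
\]
Thus every coefficient of \eqref{euler} is positive semi-definite.

For $p\equiv1\pmod3$, the coefficient of $t$ is $(u+\overline u)\mathbf I$. It dominates its block $v_p=0$, which is $\chi_p(m)\overline{\chi_p(n)}+\overline{\chi_p(m)}\chi_p(n)$. The characters in $\F(Q)$ are products of characters $\chi_p$ or $\overline{\chi_p}$ over distinct primes, so \eqref{psd} follows.

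\subsection*{Positivity of the weight}
The function
\[
\mathcal G(s)=\Gamma(s+1)\,(s-\tfrac12)\frac{\zeta(2s)}{\zeta(2s+4/3)}
\]
is holomorphic in $\Re s>-1/6$, and decays exponentially in closed vertical strips there. It is positive for real $s>-1/6$, because the pole of $\zeta(2s)$ cancels the sign change of $s-1/2$. By Fourier inversion and a shift of contour,
\[
\mathcal G(s)=\int_{\mathbb R}g_0(v)e^{sv}dv,\qquad g_0(v)\ll\min(e^{v/7},e^{-2v}),
\]
with $g_0$ real.

For $R\ge2$ let
\[
g(x)=e^{-x/2}\cosh(x/R)^{-3R/5},\qquad\mathcal H(s)=\int_{\mathbb R}g(x)e^{sx}dx .
\]
Then $\mathcal H$ is holomorphic in $-1/10<\Re s<11/10$, and $\mathcal H(s)=\mathcal H(1-s)$. The function $\varsigma=-g'/g$ takes values in $[-1/10,11/10]$, and $|\varsigma'|\le1/R$. Hence
\[
\frac{g(x-v)}{g(x)}=e^{\varsigma(x)v+O(v^2/R)},\qquad\frac{g(x-v)}{g(x)}\le\max(e^{11v/10},e^{-v/10}).
\]
By dominated convergence, $(g_0*g)(x)/g(x)=\mathcal G(\varsigma(x))+o(1)$ as $R\to\infty$, uniformly in $x$. Fix $R$ so large that $g_0*g$ is positive and $\asymp g$, and put
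\[
w(x)=\int_x^\infty(g_0*g)(v)\,dv .
\]
This function is positive and decreasing, with $w(x)\ll\min(1,e^{-11x/10})$. For $0<\Re s<11/10$ we have $\int w(x)e^{sx}dx=\mathcal G(s)\mathcal H(s)/s$.

The function $g$ extends holomorphically to a strip, with $|g(x+z)|\ll g(x)$ for real $x$ and complex $|z|\le1$. The same bound passes to $g_0*g$, and so
\begin{equation}\label{analytic}
|w(x+z)|\ll w(x)\qquad(x\in\mathbb R,\ |z|\le1).
\end{equation}

\subsection*{The orthogonality relation}
Put $T=1+Q/N^2$, and let
\[
\mathcal H_T(s)=(s-\tfrac12)\mathcal H(s)(T^{s-1/2}+T^{1/2-s}),\qquad w_T(x)=T^{-1/2}w(x-\log T)+T^{1/2}w(x+\log T).
\]
By \eqref{FE}, $\Xi_{m,n}\mathcal H_T$ is odd under $s\mapsto1-s$. Move its integral from $\Re s=21/20$ to $\Re s=-1/20$ and use this symmetry. We find that $\frac1{2\pi i}\int_{(21/20)}\Xi_{m,n}\mathcal H_T\,ds$ equals the residue of the integrand at $s=1$. Expanding the Dirichlet series gives
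\begin{equation}\label{orth}
\sum_{r\ge1}K_r(m,n)\,w_T\Big(\log\frac r{\kappa m^*n^*}\Big)=\mathbf 1_{m=n}\Delta_n,\qquad\Delta_n\ll T^{1/2}N^2\rho(n).
\end{equation}

It remains to remove the dependence of the weight on $m$ and $n$. Put
\[
x_r=\log\frac r{\kappa N^2},\qquad t_n=\log\frac{n^*}N\in[0,\eta],\qquad\mathcal K=\sum_rw_T(x_r)K_r .
\]
Let $\mu<\infty$ be the maximum of $\mathcal K[a]$ on $\|a\|=1$. By \eqref{analytic} and Cauchy's estimates,
\[
w_T(x_r-t_m-t_n)=\sum_{i,j\ge0}c_{ij}(r)t_m^it_n^j,\qquad c_{00}(r)=w_T(x_r),\qquad c_{ij}(r)\ll2^{i+j}w_T(x_r),
\]
uniformly in $T$. Multiply \eqref{orth} by $a_m\overline{a_n}$ and sum over $m,n$. Since $K_r\succeq0$, Cauchy--Schwarz bounds the term $(i,j)$ by
\[
\ll2^{i+j}\,\mathcal K[(a_nt_n^i)]^{1/2}\,\mathcal K[(a_nt_n^j)]^{1/2}\le(2\eta)^{i+j}\mu\|a\|^2 .
\]
The term $(0,0)$ is $\mathcal K[a]$. Hence $\mu\le CT^{1/2}N^2+C\eta\mu$ with $C$ absolute. Choosing $\eta$ small gives $\mu\ll T^{1/2}N^2$.

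Finally, $w_T(x_r)\ge T^{-1/2}w(\log(1/\kappa))$ for $r\le Q$. Therefore
\[
\sum_{r\le Q}K_r[a]\ll T^{1/2}\mathcal K[a]\ll TN^2\|a\|^2=(Q+N^2)\|a\|^2,
\]
and the theorem follows from \eqref{psd}. \qed

{\small
\begin{thebibliography}{99}
\bibitem{AB} L.-P. Arguin, E. Bailey, \emph{Large deviation estimates of Selberg's central limit theorem and applications}, Int. Math. Res. Not. (2023).
\bibitem{BY} S. Baier, M. P. Young, \emph{Mean values with cubic characters}, J. Number Theory \textbf{130} (2010), 879--903.
\bibitem{DFDS} C. David, A. de Faveri, A. Dunn, J. Stucky, \emph{Non-vanishing for cubic Hecke $L$-functions}, preprint (2024).
\bibitem{GZ} P. Gao, L. Zhao, \emph{Bounds for moments of cubic and quartic Dirichlet $L$-functions}, Indag. Math. \textbf{33} (2022).
\bibitem{Har} A. J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.
\bibitem{HRS} W. Heap, M. Radziwi\l\l, K. Soundararajan, \emph{Sharp upper bounds for fractional moments of the Riemann zeta function}, Q. J. Math. \textbf{70} (2019), 1387--1396.
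\bibitem{HS} W. Heap, K. Soundararajan, \emph{Lower bounds for moments of zeta and $L$-functions revisited}, Mathematika \textbf{68} (2022), 1--14.
\bibitem{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.
\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.
\bibitem{KS} J. P. Keating, N. C. Snaith, \emph{Random matrix theory and $L$-functions at $s=1/2$}, Comm. Math. Phys. \textbf{214} (2000), 91--110.
\bibitem{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. \textbf{237} (2024), 697--733.
\bibitem{PT} A. Pascadi, J. Thorner, \emph{Large sieves for $\mathrm{GL}_n$ and applications}, preprint (2025).
\bibitem{Rad} M. Radziwi\l\l, \emph{Large deviations in Selberg's central limit theorem}, arXiv:1108.5092.
\bibitem{RS} M. Radziwi\l\l, K. Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. \textbf{202} (2015), 1029--1068.
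\bibitem{S00} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=1/2$}, Ann. of Math. \textbf{152} (2000), 447--488.
\bibitem{S09} K. Soundararajan, \emph{Moments of the Riemann zeta function}, Ann. of Math. \textbf{170} (2009), 981--993.
\bibitem{Dy} \emph{The quadratic large sieve on dyadic intervals}, preprint, arXiv:2612.48721.
\end{thebibliography}}

\end{document}
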